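\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Assumptions}{Assumptions}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Fl}{\mathcal{F}\ell}
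\newcommand{\Pj}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\nb}[1]{\llbracket #1\rrbracket}

\begin{document}

\title[Exact bilinear controllability in $L^2$, and only in $L^2$]{Exact controllability of the bilinear Schr\"odinger equation in dimension three and higher: in $L^2$, and only in $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation $i\partial_t\psi=-\Delta\psi+u(t)\mu(x)\psi$ on the torus $\T^d$, $d\geq3$. We construct a real potential $\mu$, lying in $W^{-\eps,\infty}$ for every $\eps>0$, for which the equation is well posed in $L^2$ for all square integrable controls and is exactly controllable on the whole unit sphere of $L^2$, in arbitrarily small time, with one scalar control. Both properties survive every bounded perturbation of $\mu$. By the theorem of Ball, Marsden and Slemrod, no bounded potential has them.
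We also prove that $L^2$ is the only possible space. If finitely many potentials, however singular, give a well-posed equation in $H^s$ with $s>0$, then every reachable set is meagre in the sphere of $H^s$. For $s>d/2$ this obstruction extends to the nonlinear Schr\"odinger equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A quantum particle is usually steered by varying the strength of a few external fields whose shapes are fixed in advance. On the torus $\T^d=(\R/2\pi\Z)^d$ this leads to
\begin{equation}\label{NLS}\tag{NLS}
\begin{cases}
i\partial_t\psi=-\Delta\psi+(u(t)\cdot\mu(x))\psi+\kappa|\psi|^{2m}\psi,\\
\psi(0)=\psi_0.
\end{cases}
\end{equation}
Here $\mu=(\mu_1,\dots,\mu_p)$ is a family of real potentials, $u$ is a control with values in $\R^p$, $\kappa\in\R$ and $m\in\N^*$. Our main concern is the linear equation, $\kappa=0$.

The physical states form the unit sphere $\Sc$ of $L^2$, and the basic question is whether any of them can be carried exactly to any other. Two obstacles are known. First, this is impossible for bounded potentials \cite{BMS,Tur}. Second, when $d\geq3$ the eigenvalues of $-\Delta$ are too numerous for a function of time to address them separately, so the linearized equation is not controllable.

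In dimension one, singular potentials remove the first obstacle in suitable spaces $H^s$ with $s>0$ \cite{BL,BD,BDR,Ner}. Beauchard and Laurent \cite[Section 5]{BL} asked whether such results extend to other dimensions or whether this is impossible. On $\T^d$, $d\geq3$, our answer has two halves.
\begin{itemize}[leftmargin=2em,rightmargin=2em]
\item In $L^2$, one singular potential gives a well-posed equation that is exactly controllable between all states, in any positive time.
\item In $H^s$ with $s>0$, no finite family of potentials gives a well-posed equation that is exactly controllable, even locally and in large time.
\end{itemize}

\subsection{Main results}

We give $\T^d$ its normalized measure and set $e_k(x)=e^{ik\cdot x}$, so that $e_0=1$ is the ground state. We write $\|f\|_{\Fl^{\sigma,1}}=\sum_k\jb{k}^\sigma|\hat f_k|$, where $\jb k=(1+|k|^2)^{1/2}$. Note that $\Fl^{\sigma,1}\subset W^{\sigma,\infty}$.

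\subsubsection{Well-posedness with singular potentials}

\begin{Assumptions}\label{Ass}
The $\mu_j$ are real distributions, and for some $\sigma\in[0,1)$ multiplication by each of them is bounded from $H^\sigma$ to $H^{-\sigma}$.
\end{Assumptions}

For $a\in\R^p$ the operator $-\Delta+a\cdot\mu$ is then self-adjoint, with form domain $H^1$ \cite[Theorem X.17]{RS}. Hence, for every step control $u$, the linear equation has a unitary propagator $U^u(t,t')$.

\begin{definition}\label{DEF:WP}
Let $s\geq0$. The linear equation is \emph{well posed in $H^s$} if, for all $T,r>0$, there is $C>0$ such that
\begin{equation}\label{WP}
\|U^u(T,0)-U^v(T,0)\|_{\Lc(H^s)}\leq C\|u-v\|_{L^2(0,T)}
\end{equation}
for all step controls $u,v$ of norm at most $r$ in $L^2((0,T);\R^p)$.
\end{definition}

In that case the propagator has a unique continuous extension to all $u\in L^2$, and the solutions $\psi(t)=U^u(t,0)\psi_0$ belong to $C([0,T];H^s)$ and conserve mass (Lemma~\ref{LEM:prop}). The definition involves no auxiliary function space. It holds whenever the $\mu_j$ are bounded multipliers of $H^s$, and Lipschitz bounds of this kind are what the fixed point arguments of \cite{BL,BD,BDR} provide for singular potentials.

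\begin{theorem}\label{THM:WP}
Let $d\geq3$. The real distribution $\mu_*$ constructed in Section~\ref{SUB:construction} belongs to $\Fl^{-\eps,1}$ for every $\eps>0$. For every $V\in L^\infty(\T^d;\R)$, the single potential $\mu=\mu_*+V$ satisfies Assumptions~\ref{Ass}, and the linear equation is well posed in $L^2$.
\end{theorem}

\subsubsection{Small-time exact controllability}

\begin{theorem}\label{THM:control}
Let $d\geq3$, $\kappa=0$, $p=1$ and $\mu=\mu_*+V$ with $V\in L^\infty(\T^d;\R)$. For every $T>0$ and all $\psi_0,\psi_1\in\Sc$ there is $u\in L^2((0,T);\R)$ such that the solution of \eqref{NLS} satisfies
\[
\psi(0)=\psi_0,\qquad\psi(T)=\psi_1.
\]
Moreover, with a constant $C_T$ that depends only on $T$,
\[
\|u\|_{L^2(0,T)}\leq C_T\big(\|\psi_0-e_0\|_{L^2}^{1/3}+\|\psi_1-e_0\|_{L^2}^{1/3}\big).
\]
\end{theorem}

The states are not required to have any regularity, and the target is reached with its phase. A fixed ball of controls already maps $\psi_0$ onto the whole sphere.

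\begin{remark}
The potential is only slightly worse than bounded, and by \cite{BMS} it cannot be bounded. After rescaling $u$, both theorems apply to $V+\delta\mu_*$ for any $\delta\neq0$. Thus every bounded potential becomes exactly controllable after a perturbation that is arbitrarily small in $\Fl^{-\eps,1}$. On the other hand, $\mu_*$ is a lacunary series built for the purpose. We make no claim about classical singular potentials, about $d\leq2$, or about controllability when $\kappa\neq0$.
\end{remark}

\subsubsection{An obstruction at positive regularity}

Suppose that the linear equation is well posed in $H^s$, and that $s>d/2$ if $\kappa\neq0$. A solution of \eqref{NLS} on $[0,t_1]$ is then a function $\psi\in C([0,t_1];H^s)$ such that
\begin{equation}\label{mild}
\psi(t)=U^u(t,0)\psi_0-i\kappa\int_0^tU^u(t,t')\big(|\psi|^{2m}\psi\big)(t')\,dt'.
\end{equation}
Let $\Rc(\psi_0)$ be the set of all endpoints $\psi(t_1)$, with $t_1>0$ and $u\in L^2((0,t_1);\R^p)$.

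\begin{theorem}\label{THM:obstruction}
Let $d\geq3$ and $s>0$, with $s>d/2$ if $\kappa\neq0$. Let $\mu$ be any finite family of potentials satisfying Assumptions~\ref{Ass} for which the linear equation is well posed in $H^s$. Then, for every $\psi_0\in\Sc\cap H^s$, the set $\Rc(\psi_0)$ is meagre in $\Sc\cap H^s$.
\end{theorem}

With Baire's theorem, the three results give the following statement.

\begin{corollary}
Let $d\geq3$, $\kappa=0$ and $s\geq0$. There is a finite family of potentials satisfying Assumptions~\ref{Ass}, for which the equation is well posed in $H^s$ and some reachable set has nonempty interior in $\Sc\cap H^s$, if and only if $s=0$.
\end{corollary}

\subsection{State of the art on bilinear control}

\subsubsection{Compactness and the one-dimensional theory}

Ball, Marsden and Slemrod \cite{BMS} proved that, when the control operator is bounded, reachable sets are contained in countable unions of compact sets. See \cite{Tur} for the Schr\"odinger equation and \cite{BCC} for extensions. Approximate controllability in $L^2$ is not affected. It is known in large time \cite{CMSB} and, with several controls, in small time \cite{DN,BP}.

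Exact results have been obtained in smaller spaces, which the potential does not preserve. This began with Beauchard \cite{Bea}. The regularity was lowered to $H^3$ in \cite{BL} and to $H^1$ in \cite{BD}, and lost directions were recovered by quadratic terms in \cite{BMP}.

The starting point of the present work is the paper of Buffe, Duca and Robert \cite{BDR}. On the circle, they prove well-posedness and local exact controllability in $H^s$ for arbitrarily small $s>0$ in the linear case. With five controls, they obtain small-time exact controllability of \eqref{NLS} between states $\rho e^{i\theta}$ with $\rho>0$ and $\rho,\theta\in H^{1/2+}$. They also identify $s=0$ as a critical endpoint that their method does not reach. Nersesyan \cite{Ner} proves small-time global exact controllability in $H^2$ on the circle, also with five controls.

\subsubsection{Higher dimensions}

For $d\geq3$ the equation linearized at the ground state is not controllable in finite time \cite{BCKL}. The positive results we know concern radial data \cite{Moy}, controls that also depend on space \cite{Puel}, or infinite time \cite{NN2}. Following Shirikyan \cite{Shi}, Nersesyan and Nersisyan \cite{NN1} used metric entropy to exclude finite-time exact controllability in lower Sobolev spaces, for regular potentials. Theorem~\ref{THM:obstruction} also ends with an entropy count. What is new there is that it covers every $s>0$ and uses nothing about the potentials except well-posedness.

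\subsection{The techniques and scheme of the work}

There are about $K^d$ modes of frequency $K$. In $H^s$ with $s>0$, they can only be influenced by time frequencies of $u$ up to about $K^2$, and this is the source of the obstruction. In $L^2$ a transition may pass through auxiliary levels of arbitrarily high energy at no extra cost. Different targets can then be assigned different frequency bands of the control.

\subsubsection{The potential}

Let $v$ be a trigonometric polynomial, and let $g$ be an eigenfunction spread over many lattice points in general position. Our key estimate, Proposition~\ref{PROP:key}, says that multiplication by $vg$ then acts on the dynamics like the rank-two operator that exchanges $v$ and $g$. We can therefore build a potential with a prescribed diagram of couplings. It consists of infinitely many blocks of the form
\[
e_0\ \longleftrightarrow\ f\ \longleftrightarrow\ \{g_{\nu,j}\}\ \longleftrightarrow\ \{v_{\nu,j}\}.
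\]
The $v_{\nu,j}$ are given eigenfunctions. The $g_{\nu,j}$ are copies of them at high energy with the same level spacings, so that one carrier frequency drives a whole family of transitions. This is why the cost does not depend on the number of modes involved.

\subsubsection{Well-posedness}

The middle coupling is critical for $L^2$ controls. We give it de la Vall\'ee Poussin weights, which turns it into a Volterra equation with integrable kernel. Everything else is subcritical and is handled by Young's integral \cite{You}, a tool used for dispersive equations in \cite{CG}.

\subsubsection{Controllability}

Resonant averaging, as in \cite{Cha}, reduces one block to a finite-dimensional system. We solve that system explicitly by prescribing the product of the control and one amplitude, a device familiar in quantum optics \cite{VLK}. This removes an error of size $\eps$, up to any accuracy, at a cost $O(\eps^{1/3})$. Successive corrections then converge, as in the proof of the open mapping theorem.

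Section~\ref{SEC:prelim} contains the preliminary estimates. Theorem~\ref{THM:WP} is proved in Section~\ref{SEC:WP}, Theorem~\ref{THM:control} in Sections~\ref{SEC:approx} and~\ref{SEC:exact}, and Theorem~\ref{THM:obstruction} in Section~\ref{SEC:obstruction}.

\section{Preliminaries}\label{SEC:prelim}

\subsection{Notations and propagators}

We set $A=-\Delta$. The symbol $\|\cdot\|$ denotes the norm of $L^2(\T^d)$, of $\Lc(L^2)$ or of $\ell^2$. The scalar product is linear in its first argument, and $I$ always denotes a compact time interval. We work in the interaction picture:
\[
\wt B(t)=e^{itA}Be^{-itA},\qquad\wt U^u(t,t')=e^{itA}U^u(t,t')e^{-it'A}.
\]
For a bounded operator $B$ we define
\[
\nb{B}=\sup\Big\{|I|^{-1/10}\Big\|\int_Iw(t)\wt B(t)\,dt\Big\|\ :\ 0<|I|\leq1,\ \|w\|_{L^2(I;\C)}\leq1\Big\}.
\]
Then $\nb B=\nb{B^*}\leq\|B\|$. Under a tilde or inside $\nb\cdot$, a function stands for the corresponding multiplication operator. For $v,g\in L^2$ we put
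\[
(v\odot g)\psi=\Big(\int_{\T^d}\psi g\Big)v+\Big(\int_{\T^d}\psi v\Big)g.
\]
This operator is bilinear in $(v,g)$, and it is self-adjoint when $v$ and $g$ are real.

\begin{lemma}\label{LEM:prop}
Suppose that the linear equation is well posed in $H^s$. For step controls of norm at most $r$, and $t,t'\in[0,T]$ in either order,
\begin{equation}\label{lip}
\|\wt U^u(t,t')-\wt U^v(t,t')\|_{\Lc(H^{\pm s})}\leq C\|u-v\|_{L^2(I)},
\end{equation}
where $I$ is the interval with endpoints $t,t'$. Consequently $U^u$ extends by continuity to all $u\in L^2$. The extension is a unitary propagator on $L^2$, is strongly continuous in $(t,t')$ on $H^s$, and satisfies \eqref{lip} and
\begin{equation}\label{reverse}
U^u(T,0)^{-1}\psi=\overline{U^{u(T-\cdot)}(T,0)\overline\psi}.
\end{equation}
\end{lemma}

\begin{proof}
For step controls, \eqref{reverse} holds because the Hamiltonians are real. For $t'\leq t$ we have $\wt U^u(t,t')=e^{iTA}U^{u\mathbf1_I}(T,0)$, so \eqref{WP} gives \eqref{lip} in $H^s$. The case $t\leq t'$ follows from \eqref{reverse}. The bound in $H^{-s}$ follows by taking adjoints, and a bound in $L^2$ by interpolation. All the identities therefore pass to the limit. Continuity in time follows from \eqref{lip} with $v=0$.
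\end{proof}

We shall use the following form of Young's inequality \cite{You}.

\begin{lemma}\label{LEM:young}
Let $\varpi(I)=\int_I\rho$, where $\rho>0$ is integrable on $I_0$. Let $F(t)$ be a strongly measurable family of operators on $L^2$ whose norms are dominated by an integrable function. Let $a,b$ map $I_0$ to the unit ball of $L^2$. Suppose that, for all $I=[t',t]\subset I_0$,
\[
\Big\|\int_IF\Big\|\leq M\varpi(I)^\beta,\qquad\|a(t)-a(t')\|+\|b(t)-b(t')\|\leq M'\varpi(I)^\alpha,
\]
where $\alpha,\beta>0$ and $\alpha+\beta>1$. Then
\[
\Big|\int_{I_0}\jb{Fa,b}\,dt\Big|\leq C_{\alpha,\beta}M\varpi(I_0)^\beta\big(1+M'\varpi(I_0)^\alpha\big).
\]
\end{lemma}

\begin{proof}
Cut $I_0$ into $2^j$ intervals of equal $\varpi$-measure. Let $\Sigma_j$ be the integral obtained by freezing $a$ and $b$ at the left endpoint of each interval. Then
\[
|\Sigma_0|\leq M\varpi(I_0)^\beta,\qquad|\Sigma_{j+1}-\Sigma_j|\leq2^jMM'\big(2^{-j-1}\varpi(I_0)\big)^{\alpha+\beta}.
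\]
The last bound is summable, and $\Sigma_j$ tends to the integral by dominated convergence.
\end{proof}

\subsection{Lattice points and a counting estimate}

The arithmetic input is the theorem of Duke and Schulze-Pillot \cite{DS}. It implies that the points $\xi/\sqrt R$, with $\xi\in\Z^3$ and $|\xi|^2=R$, become equidistributed on $S^2$ as $R\to\infty$ with $R\equiv1\pmod4$.

\begin{lemma}\label{LEM:lattice}
Let $d\geq3$ and $\vartheta\in S^{d-1}$. For all large $R\equiv1\pmod4$ one can choose $\xi(R)\in\Z^d$ with $|\xi(R)|^2=R$, in such a way that $\xi(R)/\sqrt R\to\vartheta$.
\end{lemma}

\begin{proof}
After permuting coordinates, write $\vartheta=(\vartheta',\vartheta'')\in\R^3\times\R^{d-3}$ with $\vartheta'\neq0$. Take $\xi''\in(2\Z)^{d-3}$ at bounded distance from $\sqrt R\,\vartheta''$. The integer $R-|\xi''|^2$ is congruent to $1$ modulo $4$ and is asymptotic to $R|\vartheta'|^2$. Apply the three-dimensional result to it.
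\end{proof}

\begin{proposition}\label{PROP:key}
Let $d\geq3$ and $J>d$. For all large $R\equiv1\pmod4$ there is a real function $g=g_{J,R}$ with
\[
Ag=Rg,\qquad\|g\|=1,\qquad\|g\|_{L^4}\leq2,\qquad\|g\|_{\Fl^{0,1}}=\sqrt{2J},
\]
such that, for every fixed trigonometric polynomial $v$,
\[
\limsup_{R\to\infty}\,\nb{vg-v\odot g}\leq C_d\,J^{-1/20}\|v\|_{\Fl^{0,1}}.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: choice of $g$.}
Choose $\vartheta_1,\dots,\vartheta_J\in S^{d-1}$ so that any $d$ of them are linearly independent, any $d+1$ are affinely independent, and there is no nontrivial relation $\sum c_j\vartheta_j=0$ with $c_j\in\{0,\pm1,\pm2\}$. This can be done one point at a time, avoiding finitely many hyperplanes. Let $\xi_j=\xi_j(R)$ be given by Lemma~\ref{LEM:lattice}.

The three conditions are open. So, for fixed $k\in\Z^d$ and large $R$, the vectors $\zeta_j=k+\xi_j$ have the following properties.
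\begin{enumerate}[label=(G\arabic*)]
\item Any $d$ of the $\zeta_j$ are linearly independent.
\item There is no nontrivial relation $\sum c_j\zeta_j=0$ with $c_j\in\{0,\pm1,\pm2\}$.
\item No affine hyperplane contains $d+1$ of the $\xi_j$.
\end{enumerate}
Put $g^\pm=J^{-1/2}\sum_je_{\pm\xi_j}$ and $g=(g^++g^-)/\sqrt2$. By (G2) with $k=0$, the $\pm\xi_j$ are distinct and $\|g^\pm\|_{L^4}^4\leq2$. This gives the first four properties. By linearity and symmetry, it remains to bound
\[
E=e_kg^+-e_k\odot g^+.
\]

\textbf{Step 2: a weighted graph.}
For large $R$ we have $k\neq\xi_j$ for all $j$. A direct computation then shows that $\jb{Ee_l,e_{l'}}=J^{-1/2}$ if
\begin{equation}\label{edge}
l'=l+\zeta_j\text{ for some }j,\qquad l\neq-k,\qquad l'\neq k,
\end{equation}
and that all other entries vanish. In particular $\|E\|\leq J^{1/2}$.

Consider the bipartite graph with left vertices $l$, right vertices $l'$ and edges \eqref{edge}. An edge has the \emph{label} $j$ and the \emph{frequency} $\omega=|l'|^2-|l|^2$. Fix $I$ and $w$ as in the definition of $\nb\cdot$, and give the edge the \emph{weight}
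\[
a(\omega)=(2\pi)^{-1/2}\Big|\int_Iwe^{i\omega t}dt\Big|,\qquad\text{so that}\quad\sum_{\omega\in\Z}a(\omega)^2\leq1.
\]
Then $\|\int_Iw\wt E\|\leq(2\pi/J)^{1/2}\|\mathsf T\|$, where $\mathsf T$ is the matrix of weights.

Since $|\xi_j|^2=R$, the frequency of an edge with label $j$ can be written as
\[
\omega=2(l+k)\cdot\xi_j+R+|l+k|^2-|l|^2=2(l'-k)\cdot\xi_j-R+|l'|^2-|l'-k|^2.
\]
The vectors $l+k$ and $l'-k$ are nonzero. By (G3), at any vertex each frequency occurs at most $d$ times. By the Cauchy--Schwarz inequality,
\begin{equation}\label{star}
\text{any $D$ edges at one vertex have total weight at most $\sqrt{dD}$.}
\end{equation}
Every degree is at most $J$. By Schur's test, the edges of weight at most $1/J$ contribute at most $1$ to $\|\mathsf T\|$. Call the other edges \emph{heavy}. They have at most $J^2$ different frequencies.

\textbf{Step 3: the heavy edges are sparse.}
Let $r$ be the least integer with $2^r>2J^{3d}$. We claim that no nonempty finite subgraph of heavy edges has minimal degree at least $2r$.

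Suppose that there is one. An edge imposes the equation $2l\cdot\zeta_j=\omega-|\zeta_j|^2$ on its left vertex, and $2l'\cdot\zeta_j=\omega+|\zeta_j|^2$ on its right vertex. By (G1), a vertex is determined by its side and by the labels and frequencies of $d$ of its edges. Since $2r\geq d$, the subgraph has at most $2J^{3d}$ vertices.

On the other hand, from a fixed vertex start at least $2r(2r-1)\cdots(r+1)$ walks of length $r$ with distinct labels. By (G2), the endpoint of such a walk determines its set of labels, so at most $r!$ walks share an endpoint. The subgraph therefore has at least $\binom{2r}{r}\geq2^r$ vertices. This contradiction proves the claim.

\textbf{Step 4: conclusion.}
In any finite subgraph of heavy edges, we can thus remove the vertices one at a time, each with fewer than $2r$ remaining edges. Assign these edges to the removed vertex.

Consider the edges assigned to left vertices. By \eqref{star}, their total weight is at most $\sqrt{2rd}$ at each left vertex and at most $\sqrt{Jd}$ at each right vertex. The symmetric statement holds for the other edges. Schur's test gives
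\[
\|\mathsf T\|\leq1+2(2rd^2J)^{1/4}\leq C(J\log J)^{1/4}.
\]
Together with $\|E\|\leq J^{1/2}$, this yields
\[
\Big\|\int_Iw\wt E\,dt\Big\|\leq C\min\big\{J^{-1/5},J^{1/2}|I|^{1/2}\big\}\leq CJ^{-3/50}|I|^{1/10}.\qedhere
\]
\end{proof}

\section{The potential; existence and uniqueness of solutions}\label{SEC:WP}

\subsection{Construction of the potential}\label{SUB:construction}

A \emph{pattern} $\Dc$ consists of an integer $q\in4\N$ with $q\geq40$, an integer $L\geq1$, and real functions $v_{\nu,j}$ indexed by $1\leq\nu\leq2q$ and $|j|<2L$. We require that $v_{\nu,j}=0$ unless $0\leq j\leq L$, that the nonzero $v_{\nu,j}$ be orthonormal, and that
\[
Av_{\nu,j}=(r_\nu+qj)v_{\nu,j},\qquad r_\nu=\lceil\nu/2\rceil.
\]
To a pattern we attach the weights
\[
\gamma_j=\Big(\frac1{2q}\min\Big\{1,2-\frac{|j|}L\Big\}\Big)^{1/2},\qquad|j|<2L.
\]

Let $q$ be as above, and let $h$ be a trigonometric polynomial of mean zero with coefficients in $\Q+i\Q$. There is a pattern with this $q$ such that $h$ lies in the complex span of the $v_{\nu,j}$. Indeed, each integer $\lambda\geq1$ equals $r_\nu+qj$ for exactly two pairs $(\nu,j)$ with $j\geq0$. We use these for an orthonormal basis of the span of the real and imaginary parts of the component of $h$ in $\ker(A-\lambda)$.

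Fix one such pattern for each pair $(q,h)$. List these countably many patterns as $(\Dc_n)_{n\geq1}$, repeating each of them infinitely often.

We construct real trigonometric polynomials $Q_n$, the \emph{blocks}, by induction. Write $\mu_*^N=Q_1+\dots+Q_N$, with $\mu_*^0=0$. At stage $n$, let $\Dc_n=(q,L,(v_{\nu,j}))$. Choose $\varrho_n\geq n$ so that the ball $\{|k|\leq\varrho_n\}$ contains the Fourier supports of the $v_{\nu,j}$ and of all functions introduced at earlier stages. Put
\[
\eps_n=2^{-n}\big(1+\|\mu_*^{n-1}\|_{\Fl^{0,1}}\big)^{-1},\qquad\Lambda_n=\eps_n^{-4}+8\varrho_n^2+2qL.
\]
We shall choose integers $R_0,\dots,R_{2q}$ congruent to $1$ modulo $4$, with
\[
R_0\geq4\Lambda_n,\qquad R_\nu\geq4R_{\nu-1},
\]
and functions $f$ and $g_{\nu,j}$ from Proposition~\ref{PROP:key}, with eigenvalues $R_0$ and $R_\nu+qj$ respectively. The block, and the operator it imitates, are
\[
Q_n=f+\sum_{\nu,j}(v_{\nu,j}+\gamma_jf)\,g_{\nu,j},\qquad B_n=e_0\odot f+\sum_{\nu,j}(v_{\nu,j}+\gamma_jf)\odot g_{\nu,j}.
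\]
We require
\begin{gather}
\nb{e_k\chi-e_k\odot\chi}\leq\eps_n\qquad\text{for }|k|\leq\varrho_n\text{ and }\chi\in\{f,g_{\nu,j}\},\label{C1}\\
\nb{Q_n-B_n}\leq2^{-n},\qquad\|Q_n\|_{\Fl^{-1/n,1}}\leq2^{-n}.\label{C2}
\end{gather}
To achieve this, first choose the parameter $J$ of $f$ large, and then $R_0$ large. With $f$ now fixed, choose the parameter $J$ of the $g_{\nu,j}$ large, and then $R_1,\dots,R_{2q}$ large. Proposition~\ref{PROP:key} gives \eqref{C1} and the first half of \eqref{C2}. The second half holds because, in each of the two choices, the $\Fl^{0,1}$ norms stay bounded while the Fourier supports go to infinity. We define
\[
\mu_*=\sum_{n\geq1}Q_n.
\]
By \eqref{C2}, the series converges in $\Fl^{-\eps,1}$ for every $\eps>0$.

We record the structure of $B_n$. Set $G=\sum_{\nu,j}\gamma_jg_{\nu,j}$ and
\[
W_{n,0}\psi=\jb{\psi,e_0}f,\qquad W_{n,\nu}\psi=\sum_j\jb{\psi,v_{\nu,j}}g_{\nu,j},\qquad H_n=G\odot f.
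\]
Then $B_n=H_n+\sum_{\nu=0}^{2q}(W_{n,\nu}+W_{n,\nu}^*)$, and
\begin{equation}\label{carriers}
\wt W_{n,\nu}(t)=e^{i\omega_\nu t}W_{n,\nu},\qquad\wt H_n(t)=\sum_{\nu=1}^{2q}\big(e^{i\sigma_\nu t}C_\nu(t)+e^{-i\sigma_\nu t}C_\nu(t)^*\big).
\end{equation}
Here $C_\nu(t)\psi=\jb{\psi,f}\sum_j\gamma_je^{iqjt}g_{\nu,j}$, and the \emph{carriers} of the block are
\[
\omega_0=R_0,\qquad\omega_\nu=R_\nu-r_\nu,\qquad\sigma_\nu=R_\nu-R_0\qquad(1\leq\nu\leq2q).
\]
The growth conditions have three consequences.
\begin{enumerate}[label=(F\arabic*)]
\item The functions $f,g_{\nu,j}$ of all the blocks have pairwise distinct eigenvalues. Those of block $n$ exceed $\varrho_n^2$.
\item The carriers $\omega_0<\sigma_1<\omega_1<\dots<\sigma_{2q}<\omega_{2q}$ of block $n$ are at least $\Lambda_n$, and so are their mutual distances.
\item If the $\omega_\nu$ of all the blocks are listed in order, each is at least twice the previous one.
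\end{enumerate}

\subsection{Uniform estimates for the truncated potentials}

Fix $V\in L^\infty(\T^d;\R)$ and let $\mu^N=\mu_*^N+V$. This potential is bounded, so it has a classical unitary propagator $U_N^u$ for every $u\in L^2$. We split
\[
\mu^N=H+Y,\qquad H=\sum_{n\leq N}H_n.
\]
The constants in this subsection do not depend on $N$.

\begin{lemma}\label{LEM:Y}
We have $\nb Y\leq C+\|V\|_{L^\infty}$.
\end{lemma}

\begin{proof}
By \eqref{C2}, it suffices to bound $\nb W$, where $W$ is the sum of all $W_{n,\nu}$ with $n\leq N$. These operators are contractions, and their ranges are orthogonal by (F1). So \eqref{carriers} gives
\[
\Big\|\int_Iw\wt W\,dt\Big\|^2\leq\sum_\omega\Big|\int_Iwe^{i\omega t}dt\Big|^2,
\]
where $\omega$ runs over the sequence in (F3). In that sequence a sum $\omega+\omega'$ determines the pair $\{\omega,\omega'\}$. Hence, for $|I|\leq1$,
\[
\Big\|\sum c_\omega e^{i\omega t}\Big\|_{L^2(I)}\leq|I|^{1/4}\Big\|\sum c_\omega e^{i\omega t}\Big\|_{L^4(0,2\pi)}\leq C|I|^{1/4}\|c\|.
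\]
By duality, $\|\int_Iw\wt W\|\leq C|I|^{1/4}\|w\|_{L^2(I)}$.
\end{proof}

Let $S^u(t)$ be the unitary solution of $i\dot S^u=u\wt HS^u$ with $S^u(0)=\mathrm{Id}$.

\begin{lemma}\label{LEM:H}
If $u,v$ have norm at most $r$ in $L^2((0,1);\R)$, then for all $I\subset[0,1]$ and $w\in L^2(I)$,
\[
\Big\|\int_Iw\,(S^v)^*\wt HS^u\,dt\Big\|\leq C(1+r)\|w\|_{L^2(I)}.
\]
\end{lemma}

\begin{proof}
The spaces spanned by the $f,g_{\nu,j}$ of the different blocks are mutually orthogonal and invariant under $A$ and $H$, and $H$ vanishes on their orthogonal complement. The operator in question is therefore block diagonal, and it suffices to consider one block.

Let $\xi$ be a unit vector of that block and let $\psi(t)=e^{-itA}S^u(t)\xi$. Since $\jb{e^{-itA}f,G}=0$, Duhamel's formula gives
\[
\jb{\psi(t),G}=\jb{e^{-itA}\xi,G}-i\int_0^t\jb{e^{-i(t-t')A}G,G}\,u(t')\jb{\psi(t'),f}\,dt'.
\]
The first term has norm at most $\sqrt{2\pi}$ in $L^2(0,1)$, because the $g_{\nu,j}$ have distinct integer eigenvalues and $\gamma_j\leq1$. The kernel satisfies
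\[
|\jb{e^{-itA}G,G}|\leq2q\Big|\sum_j\gamma_j^2e^{-iqjt}\Big|=|2\mathcal K_{2L}(qt)-\mathcal K_L(qt)|,
\]
where $\mathcal K_L(t)=\sum_{|j|<L}(1-|j|/L)e^{ijt}\geq0$ is the Fej\'er kernel. Its norm in $L^1(0,2\pi)$ is thus at most $6\pi$. Since $|\jb{\psi,f}|\leq1$ by unitarity, we obtain
\[
\|\jb{\psi,G}\|_{L^2(0,1)}\leq\sqrt{2\pi}+6\pi r.
\]
The same holds for $\psi'(t)=e^{-itA}S^v(t)\xi'$. We conclude from the bound $|\jb{H_n\psi,\psi'}|\leq|\jb{\psi,G}|+|\jb{\psi',G}|$.
\end{proof}

\begin{proposition}\label{PROP:lip}
If $u,v$ have norm at most $r$ in $L^2((0,1);\R)$ and $0\leq t'\leq t\leq1$, then
\[
\|\wt U_N^u(t,t')-\wt U_N^v(t,t')\|\leq C\|u-v\|_{L^2(t',t)},
\]
where $C$ depends only on $r$ and $\|V\|_{L^\infty}$.
\end{proposition}

\begin{proof}
By cutting off the controls, we may assume $t'=0$, $t=1$ and $u\neq v$. Put
\[
w=\frac{u-v}{\|u-v\|_{L^2}},\qquad\varpi(I)=\int_I(1+u^2+v^2+w^2)\,dt.
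\]
Lemma~\ref{LEM:H}, with $(u,0,u)$ in place of $(u,v,w)$, shows that the increment of $S^u$ over $I$ has norm at most $C\varpi(I)^{1/2}$. The same is true of $S^v$.

By Lemma~\ref{LEM:Y}, we have $\|\int_Iz\wt Y\|\leq C\varpi(I)^{3/5}$ for $z\in\{u,v,w\}$. Since $\frac12+\frac35>1$, Lemma~\ref{LEM:young} gives
\begin{equation}\label{SYS}
\Big\|\int_Iz\,(S')^*\wt YS\,dt\Big\|\leq C\varpi(I)^{3/5}\qquad\text{for }S,S'\in\{S^u,S^v\}.
\end{equation}

Write $\wt U_N^u(t,0)=S^u(t)Z^u(t)$. Then $Z^u$ is unitary and $i\dot Z^u=u(S^u)^*\wt YS^uZ^u$. Let $M$ be the supremum of $\|Z^u(t)-Z^u(t')\|\,\varpi(I)^{-3/5}$ over the intervals $I=[t',t]$ with $\varpi(I)\leq\varpi_0$. It is finite, because $Y$ is bounded for fixed $N$. By \eqref{SYS} and Lemma~\ref{LEM:young},
\[
M\leq C(1+M\varpi_0^{3/5}).
\]
So $M\leq2C$ if $\varpi_0$ is small, independently of $N$. For larger intervals we use the trivial bound $2$. Thus the increments of $Z^u$, and likewise those of $Z^v$, are at most $C\varpi(I)^{3/5}$ on every interval.

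Finally,
\[
\wt U_N^v(1,0)^*\,\wt U_N^u(1,0)-\mathrm{Id}=-i\|u-v\|_{L^2}\int_0^1(Z^v)^*FZ^u\,dt,\qquad F=w(S^v)^*(\wt H+\wt Y)S^u.
\]
By Lemma~\ref{LEM:H} and \eqref{SYS}, $\|\int_IF\|\leq C\varpi(I)^{1/2}$. One more application of Lemma~\ref{LEM:young} bounds the integral by $C$.
\end{proof}

\subsection{Proof of Theorem~\ref{THM:WP}}

Since $\jb k\leq2\jb l\jb{l+k}$, multiplication by $e_k$ has norm $O(\jb k^{-\eps})$ from $H^\eps$ to $H^{-\eps}$. So $\mu=\mu_*+V$ satisfies Assumptions~\ref{Ass}, and $\mu^N\to\mu$ in $\Lc(H^1,H^{-1})$.

For each $a\in\R$, it follows that $A+a\mu^N\to A+a\mu$ in the norm resolvent sense, and the unitary groups converge strongly \cite[Theorems VIII.25 and VIII.21]{RS}. Hence $U_N^u\to U^u$ strongly for step controls. Proposition~\ref{PROP:lip} passes to the limit and gives \eqref{WP} with $s=0$ for $T\leq1$. Larger times follow by composing unitary operators. \qed

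\medskip
Because the Lipschitz bounds are uniform in $N$, we also obtain
\begin{equation}\label{strong}
U_N^u(t,t')\to U^u(t,t')\quad\text{strongly, for every }u\in L^2.
\end{equation}

\section{Small-time approximate controllability with a uniform cost}\label{SEC:approx}

In this section and the next, $\mu=\mu_*+V$ and $\kappa=0$. For $q\in4\N$ with $q\geq40$ we set $\tau_q=12\pi/q<1$.

\begin{proposition}\label{PROP:approx}
There is a constant $C_q$, depending only on $q$, with the following property. For every $\psi\in\Sc$ and $\eta>0$ there is $u\in L^2((0,2\tau_q);\R)$ such that
\[
\|U^u(2\tau_q,0)\psi-e_0\|\leq\eta,\qquad\|u\|_{L^2}\leq C_q\|\psi-e_0\|^{1/3}.
\]
\end{proposition}

The essential point is that the cost does not depend on $\eta$.

\subsection{A reduced system}

Fix a pattern $\Dc$ from the list, and an index $n$ with $\Dc_n=\Dc$. Let $\Mc_n$ be the space with orthonormal basis $e_0$, $f$, the nonzero $v_{\nu,j}$ and the $g_{\nu,j}$. Given complex envelopes $\mathbf z=(z_0,\dots,z_{2q},y_1,\dots,y_{2q})$ on $[0,\tau_q]$, we shall use the real control
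\begin{equation}\label{un}
u_n(t)=2\operatorname{Re}\Big(\sum_{\nu=0}^{2q}z_\nu(t)e^{-i\omega_\nu t}+\sum_{\nu=1}^{2q}y_\nu(t)e^{-i\sigma_\nu t}\Big).
\end{equation}
By \eqref{carriers}, the resonant part of $u_n\wt B_n$ is
\[
\Hc(t)=\sum_{\nu=0}^{2q}\big(z_\nu W_{n,\nu}+\bar z_\nu W_{n,\nu}^*\big)+\sum_{\nu=1}^{2q}\big(y_\nu C_\nu(t)+\bar y_\nu C_\nu(t)^*\big).
\]
For $\Phi=ae_0+cf+\sum x_{\nu,j}v_{\nu,j}+\sum b_{\nu,j}g_{\nu,j}$, the equation $i\dot\Phi=\Hc\Phi$ reads
\begin{equation}\label{reduced}
\begin{aligned}
i\dot a&=\bar z_0c,&\qquad i\dot c&=z_0a+\sum_{\nu,j}\bar y_\nu\gamma_je^{-iqjt}b_{\nu,j},\\
i\dot x_{\nu,j}&=\bar z_\nu b_{\nu,j},&i\dot b_{\nu,j}&=z_\nu x_{\nu,j}+y_\nu\gamma_je^{iqjt}c.
\end{aligned}
\end{equation}
When $v_{\nu,j}=0$, we set $x_{\nu,j}\equiv0$ and omit its equation. This system depends on $\Dc$ but not on $n$.

\begin{lemma}\label{LEM:reduced}
Let $\Phi_0=a_0e_0+\sum x^0_{\nu,j}v_{\nu,j}$ be a unit vector with $|a_0|\geq\frac14$, and let $\eps=\|\Phi_0-e_0\|$. There are envelopes with $\|\mathbf z\|_{L^2(0,\tau_q)}\leq C_q\eps^{1/3}$ that steer \eqref{reduced} from $\Phi_0$ to $e_0$ in time $\tau_q$. The constant depends only on $q$.
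\end{lemma}

\begin{proof}
We may assume $\eps>0$. Define $\alpha\in(0,\frac\pi2]$ by $\sin\alpha=\min\{1,2\eps^{1/3}\}$. We have
\begin{equation}\label{Gamma}
\|x^0\|\leq\sin^3\alpha,\qquad\Gamma^2:=|a_0|^2\sin^2\alpha-\|x^0\|^2\cot^2\alpha\geq\tfrac1{16}\sin^2\alpha.
\end{equation}
This is clear if $\alpha=\frac\pi2$. Otherwise it follows from $\|x^0\|\leq\eps=\frac18\sin^3\alpha$ and $|a_0|\geq\frac78$.

We proceed in six stages, each of length $\ell=2\pi/q$. Envelopes that are not mentioned are zero.

\emph{Stage 1: populate $f$.} The choice $z_0=i\alpha/\ell$ takes $(a,c)$ to $(a_0\cos\alpha,a_0\sin\alpha)$.

\emph{Stage 2: create $b=\beta$, where $\beta=x^0\cot\alpha$.} On the current interval $[t_0,t_1]$, set
\[
\eta_\nu(t)=\frac{i}{\ell\gamma_0}\sum_{j=0}^L\beta_{\nu,j}e^{-iqjt},\qquad b_{\nu,j}(t)=-i\gamma_j\int_{t_0}^t\eta_\nu(t')e^{iqjt'}dt'.
\]
Recall that $\gamma_j\leq\gamma_0=(2q)^{-1/2}$, with equality for $0\leq j\leq L$. Orthogonality gives $b(t_1)=\beta$ and $\|(\eta_\nu)_\nu\|_{L^2}\leq C_q\|\beta\|$. Bessel's inequality gives $\|b(t)\|\leq\|\beta\|$ for all $t$.

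Now let $c$ solve the scalar equation
\[
i\dot c=\frac1{\bar c}\sum_{\nu,j}\bar\eta_\nu\gamma_je^{-iqjt}b_{\nu,j},
\]
and put $y_\nu=\eta_\nu/c$. As long as $c\neq0$, this defines a solution of \eqref{reduced}, so $|c|^2+\|b\|^2$ is constant. Therefore $|c|\geq\Gamma$, and $c$ exists on the whole interval. At its end, $|c|=\Gamma$. By \eqref{Gamma}, the cost is at most $C_q\|\beta\|/\Gamma\leq C_q\sin\alpha$.

\emph{Stage 3: cancel $x$.} Take $z_\nu=i\alpha/\ell$ for $1\leq\nu\leq2q$. This maps $(x,b)$ to
\[
(x\cos\alpha-b\sin\alpha,\ x\sin\alpha+b\cos\alpha)=(0,\ x^0/\sin\alpha).
\]

\emph{Stage 4: return $b$ to $f$.} Define $\eta_\nu$ as in Stage 2, now with $\beta=x^0/\sin\alpha$. Prescribe
\[
b_{\nu,j}(t)=-i\gamma_j\int_t^{t_1}\eta_\nu(t')e^{iqjt'}dt',
\]
and argue as before with $-\eta_\nu$ in place of $\eta_\nu$. Again $\|b(t)\|\leq\|\beta\|$, so $|c|\geq\Gamma$. At the end $b=0$. The cost is at most $C_q\|\beta\|/\Gamma\leq C_q\sin\alpha$.

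\emph{Stage 5: return $f$ to $e_0$.} We now have $a=a_0\cos\alpha$ and
\[
|c|^2=|a_0|^2\sin^2\alpha+\|x^0\|^2\leq2\sin^2\alpha.
\]
A constant $z_0$ of modulus $\arcsin|c|/\ell$ and suitable argument takes $(a,c)$ to $(e^{i\varphi},0)$, where $\varphi=\arg a_0\in[-\pi,\pi]$. Note that $|e^{i\varphi}-1|\leq2\eps$, so $|\varphi|\leq\pi\eps$.

\emph{Stage 6: correct the phase.} Assume $\varphi\neq0$ and measure time from the start of this stage. Take $z_0=\rho e^{-2i\lambda t}$, where
\[
\lambda\ell=\operatorname{sgn}(\varphi)(\pi-|\varphi|),\qquad(\rho^2+\lambda^2)\ell^2=\pi^2.
\]
The vector $(e^{-i\lambda t}a,e^{i\lambda t}c)$ evolves under the constant Hamiltonian $\left(\begin{smallmatrix}\lambda&\rho\\\rho&-\lambda\end{smallmatrix}\right)$, whose propagator at time $\ell$ is $-\mathrm{Id}$. So $c$ returns to $0$ and $a$ is multiplied by $-e^{i\lambda\ell}=e^{-i\varphi}$. Since $\rho^2\ell^2\leq2\pi|\varphi|$, the cost is at most $C_q\eps^{1/2}$.

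The final state is $e_0$, and the total cost is at most $C_q\eps^{1/3}$.
\end{proof}

\subsection{Averaging}

\begin{lemma}\label{LEM:average}
Fix $\Dc$, smooth envelopes $\mathbf z$ on $[0,\tau_q]$, and a solution $\Phi$ of \eqref{reduced} of norm one. View $\Phi$ as a curve in $\Mc_n$. As $n\to\infty$ along the indices with $\Dc_n=\Dc$,
\[
\|\wt U^{u_n}(\tau_q,0)\Phi(0)-\Phi(\tau_q)\|\to0.
\]
\end{lemma}

\begin{proof}
Constants may depend on $\Dc$, $\mathbf z$ and $V$, but not on $n$ or $N$. The controls $u_n$ are uniformly bounded. We shall prove that, for each basis vector $\chi$ of $\Mc_n$,
\begin{equation}\label{defect}
\Big\|\int_I\big(u_n\wt{\mu^N}-\Hc\big)\chi\,dt\Big\|\leq o(1)\,|I|^{3/5}\qquad(n\to\infty),
\end{equation}
uniformly in $N\geq n$ and $I\subset[0,\tau_q]$.

This suffices. Indeed,
\[
\wt U_N^{u_n}(\tau_q,0)^*\Phi(\tau_q)-\Phi(0)=i\int_0^{\tau_q}\wt U_N^{u_n}(t,0)^*\big(u_n\wt{\mu^N}-\Hc\big)\Phi\,dt.
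\]
The curve $\Phi$ is Lipschitz, and $\wt U_N^{u_n}(\cdot,0)$ is uniformly $\frac12$-H\"older by Proposition~\ref{PROP:lip}. Apply Lemma~\ref{LEM:young} with $\varpi(I)=|I|$ and with $F$ the restriction of $u_n\wt{\mu^N}-\Hc$ to $\Mc_n$, whose dimension is fixed. The right-hand side is $o(1)$ uniformly in $N$, and we let $N\to\infty$ using \eqref{strong}.

To prove \eqref{defect}, we use the elementary bound
\begin{equation}\label{osc}
\Big|\int_I\zeta(t)e^{i\lambda t}dt\Big|\leq C\|\zeta\|_{C^1}\min\{|I|,|\lambda|^{-1}\}\leq C\|\zeta\|_{C^1}|I|^{3/4}|\lambda|^{-1/4}
\end{equation}
and the decomposition
\[
\mu^N=B_n+\sum_{n<n'\leq N}B_{n'}+\sum_{n\leq n'\leq N}(Q_{n'}-B_{n'})+\big(\mu_*^{n-1}+V\big).
\]

\emph{The active block.} By (F2), $(u_n\wt B_n-\Hc)\chi$ is a sum of boundedly many terms $\zeta(t)e^{i\lambda t}\chi'$. Here $\chi'$ is a basis vector, $\zeta$ is smooth and independent of $n$, and $|\lambda|\geq\Lambda_n$. The contribution is at most $C\Lambda_n^{-1/4}|I|^{3/4}$.

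\emph{The later blocks.} For $n'>n$, (F1) gives $B_{n'}\chi=\sum_\nu W_{n',\nu}\chi$. By (F3), the frequencies $\omega$ of these operators grow geometrically and are at least twice every carrier of $u_n$. By \eqref{osc}, the contribution is at most $C|I|^{3/4}\sum\omega^{-1/4}\leq C\Lambda_n^{-1/4}|I|^{3/4}$.

\emph{The remainders.} By \eqref{C2}, they contribute at most $C2^{-n}|I|^{3/5}$.

\emph{The earlier blocks and $V$.} We claim that
\begin{equation}\label{ek}
\Big\|\int_Iu_n\,\wt{e_k}\,\chi\,dt\Big\|\leq C\eps_n|I|^{3/5}\qquad\text{for }|k|\leq\varrho_n.
\end{equation}
Suppose first that $\chi$ is $e_0$ or one of the $v_{\nu,j}$. Decompose the function $e_k\chi$ into its orthogonal spectral components. The time frequencies in $\wt{e_k}(t)\chi$ are at most $4\varrho_n^2\leq\Lambda_n/2$ in modulus. So \eqref{ek} follows from \eqref{osc} and $\Lambda_n^{-1/4}\leq\eps_n$.

Suppose now that $\chi$ is $f$ or one of the $g_{\nu,j}$, with eigenvalue $R$. Then
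\[
\wt{e_k}(t)\chi=e^{-iRt}\,\wt{(e_k\chi)}(t)\,e_0.
\]
By \eqref{C1}, we may replace $e_k\chi$ by $e_k\odot\chi$ at a cost $C\eps_n|I|^{3/5}$. Since $(e_k\odot\chi)e_0=\mathbf1_{k=0}\,\chi$, what remains is $\mathbf1_{k=0}(\int_Iu_n)\chi$. This is bounded by \eqref{osc}, and \eqref{ek} is proved.

Given $\delta>0$, write $V=V'+V''$ with $V'$ a trigonometric polynomial and $\|V''\|_{L^4}\leq\delta$. For large $n$, \eqref{ek} shows that $\mu_*^{n-1}+V'$ contributes at most
\[
C\eps_n\big(\|\mu_*^{n-1}\|_{\Fl^{0,1}}+\|V'\|_{\Fl^{0,1}}\big)|I|^{3/5}=o(1)\,|I|^{3/5}.
\]
The basis vectors are bounded in $L^4$ independently of $n$, so $V''$ contributes at most $C\delta|I|$. Since $\delta$ is arbitrary, \eqref{defect} follows.
\end{proof}

\subsection{Proof of Proposition~\ref{PROP:approx}}

Write $\psi=a_0e_0+h$ with $h\perp e_0$, and suppose first that $|a_0|\geq\frac14$. Approximate $h$ by a vector $h'$ of the same norm that is a multiple of a mean-zero trigonometric polynomial with coefficients in $\Q+i\Q$. The state $\Phi_0=a_0e_0+h'$ is as close to $\psi$ as we wish, and $\|\Phi_0-e_0\|=\|\psi-e_0\|$.

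Some pattern in the list, with the given $q$, has $h'$ in the span of its $v_{\nu,j}$. Apply Lemma~\ref{LEM:reduced} to it. Then approximate the envelopes in $L^2$ by smooth ones of no greater norm, which changes the endpoint of \eqref{reduced} arbitrarily little.

Now use Lemma~\ref{LEM:average}, the unitarity of the propagator and the identity $e^{-itA}e_0=e_0$. For a suitable large $n$, the control \eqref{un} satisfies
\[
\|U^{u_n}(\tau_q,0)\psi-e_0\|\leq\eta,\qquad\|u_n\|_{L^2}\leq2\sqrt{4q+1}\,\|\mathbf z\|_{L^2}\leq C_q\|\psi-e_0\|^{1/3}.
\]
Extending it by zero to $(0,2\tau_q)$ does not change the distance to $e_0$.

If $|a_0|<\frac14$, then $\|\psi-e_0\|\geq1$. There is $\psi'\in\Sc$ with $|\jb{\psi',e_0}|=\frac14$ and $\|\psi-\psi'\|\leq\arcsin\frac14<\frac13$. A control that brings $\psi'$ within $\frac16$ of $e_0$ in time $\tau_q$ brings $\psi$ within $\frac12$ of $e_0$. The first case then applies on $(\tau_q,2\tau_q)$. The total cost is at most a constant depending only on $q$. \qed

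\section{Proof of Theorem~\ref{THM:control}}\label{SEC:exact}

We first steer $\psi_0$ exactly to $e_0$ in time $T/2$. We may assume $\eps=\|\psi_0-e_0\|>0$. Choose admissible integers $q_1,q_2,\dots$, depending only on $T$, such that $T_*=\sum_l2\tau_{q_l}\leq T/2$. Let $t_l$ denote the partial sums, with $t_0=0$. Choose $\eta_l\in(0,2^{-l}]$ so that
\[
C_{q_{l+1}}\eta_l^{1/3}\leq2^{-l}\eps^{1/3}.
\]

Apply Proposition~\ref{PROP:approx} successively on the intervals $(t_{l-1},t_l)$, starting from the state already reached and with accuracy $\eta_l$. The first control has norm at most $C_{q_1}\eps^{1/3}$, and the control on $(t_l,t_{l+1})$ has norm at most $2^{-l}\eps^{1/3}$. Their concatenation $u$, extended by zero, therefore belongs to $L^2(0,T/2)$, with
\[
\|u\|_{L^2}\leq(C_{q_1}+1)\eps^{1/3}.
\]

By Theorem~\ref{THM:WP} and Lemma~\ref{LEM:prop}, the corresponding solution is continuous on $[0,T/2]$ with values in $L^2$. Since $\|\psi(t_l)-e_0\|\leq2^{-l}$, we get $\psi(T_*)=e_0$. As $e_0$ is stationary for the zero control, $\psi(T/2)=e_0$.

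In the same way, steer $\overline{\psi_1}$ to $e_0$ in time $T/2$. By \eqref{reverse}, the time-reversed control steers $e_0$ to $\psi_1$. Concatenating the two controls proves the theorem. \qed

\section{The obstruction in \texorpdfstring{$H^s$}{Hs}: proof of Theorem~\ref{THM:obstruction}}\label{SEC:obstruction}

We now work under the hypotheses of Theorem~\ref{THM:obstruction}. Fix $r\in\N^*$ and $T=2\pi r$. All controls have norm at most $r$ in $L^2((0,T);\R^p)$, and constants may depend on $r$, $s$, $\mu$, $\kappa$ and $m$. Let $\Pj_{\leq K}$ be the Fourier projection onto $\{\jb k\leq K\}$. For dyadic $L\geq1$, let $\Pj_L$ be the projection onto $\{L\leq\jb k<2L\}$.

\subsection{Stability under weak perturbations of the control}

\begin{proposition}\label{PROP:weak}
There are $C,c>0$ with the following property. If $K\geq2$ and
\begin{equation}\label{close}
\sup_{0\leq t\leq T}\Big|\int_0^t(u-v)\,dt'\Big|\leq\eta:=K^{-5/2},
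\end{equation}
then, for all $0\leq t'\leq t\leq T$,
\[
\|\Pj_{\leq K}(U^u(t,t')-U^v(t,t'))\|_{\Lc(H^s)}\leq CK^{-c}.
\]
\end{proposition}

\begin{proof}
Put $w=u-v$. By density, we may assume that $u,v$ are step controls and that $|\int_Iw|\leq3\eta$ for all $I$. The propagators then preserve the form domain $H^1$.

For trigonometric polynomials $f,g$, let $a(\tau)=\wt U^u(\tau,t')f$ and $b(\tau)=\wt U^v(\tau,t)g$. Differentiating $\jb{a,b}$ gives
\begin{equation}\label{duh}
\jb{(\wt U^u(t,t')-\wt U^v(t,t'))f,g}=-i\int_{t'}^t\jb{(w\cdot\wt\mu)a,b}\,d\tau.
\end{equation}

\textbf{Step 1: a bound for free solutions.}
Let $\mathsf F(\tau)=\jb{\wt\mu(\tau)f,g}\in\C^p$. Apply \eqref{duh} on $[0,T]$ to the pair of controls $(\eps z,0)$, where $z$ is a fixed step function. As $\eps\to0$, the curve $a$ stays bounded in $H^1$ and tends to $f$ in $L^2$, hence also in $H^\sigma$. Dividing by $\eps$ and using \eqref{lip}, we get
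\[
\Big|\int_0^Tz\cdot\mathsf F\,d\tau\Big|\leq C\|z\|_{L^2}\min\big\{\|f\|_{H^s}\|g\|_{H^{-s}},\ \|f\|_{H^{-s}}\|g\|_{H^s}\big\}.
\]
Take for $f,g$ unit vectors in the ranges of $\Pj_{L_1},\Pj_{L_2}$, and set
\[
L_*=\max\{L_1,L_2\},\qquad\varrho=\big(\min\{L_1,L_2\}/L_*\big)^s.
\]
Then $\|\mathsf F\|_{L^2(0,T)}\leq C\varrho$. Since $\mathsf F$ is a trigonometric polynomial of degree at most $4L_*^2$, we also have $\|\mathsf F\|_{L^\infty}\leq C\varrho L_*$ and $\|\mathsf F'\|_{L^2}\leq C\varrho L_*^2$.

Let $F=\Pj_{L_2}(w\cdot\wt\mu)\Pj_{L_1}$ and $\varpi=\varpi(I)=\int_I(1+|u|^2+|v|^2)$. The three bounds on $\mathsf F$, with an integration by parts for the last one, give
\begin{equation}\label{three}
\Big\|\int_IF\Big\|\leq C\varrho\min\big\{\varpi^{1/2},\ L_*\varpi,\ \eta L_*+\eta L_*^2\varpi^{1/2}\big\}.
\end{equation}
Let $\delta=\min\{1/40,s/10\}$ and $L_0=K^{9/8}$. Interpolating between the first two terms of the minimum, we obtain
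\begin{equation}\label{high}
\Big\|\int_IF\Big\|\leq C\varrho L_*^{2\delta}\varpi^{1/2+\delta}.
\end{equation}
If $L_*\leq L_0$, the minimum of the last two terms is at most
\[
(\eta^{1/2}L_0+\eta L_0^2)\varpi^{1/2}\leq2K^{-1/8}\varpi^{1/2}.
\]
Interpolating this with $L_0\varpi$ gives
\begin{equation}\label{low}
\Big\|\int_IF\Big\|\leq C\varrho K^{5\delta/2-1/8}\varpi^{1/2+\delta}\leq C\varrho K^{-1/16}\varpi^{1/2+\delta}.
\end{equation}

\textbf{Step 2: summation.}
Return to \eqref{duh}, now with $\|f\|_{H^s}=\|g\|_{H^{-s}}=1$ and $g=\Pj_{\leq K}g$. Then $\|g\|_{H^s}\leq K^{2s}$. By \eqref{lip}, the curves
\[
L_1^s\,\Pj_{L_1}a,\qquad L_2^{-s}\,\Pj_{L_2}b,\qquad K^{-2s}L_2^s\,\Pj_{L_2}b
\]
are bounded in $L^2$ by $C$, and their increments are at most $C\varpi^{1/2}$. Since $a$ and $b$ are continuous in $H^1$, we may expand \eqref{duh} dyadically. We apply Lemma~\ref{LEM:young} to each term.

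If $L_*\leq L_0$, then by \eqref{low} the term is at most $C\varrho K^{-1/16}L_1^{-s}L_2^s\leq CK^{-1/16}$. There are $O(\log^2K)$ such terms.

If $L_*>L_0$, then by \eqref{high} the term is at most
\[
C\varrho L_*^{2\delta}K^{2s}(L_1L_2)^{-s}=CK^{2s}L_*^{2\delta-2s}.
\]
The sum of these terms is at most $CK^{2s}L_0^{2\delta-2s}\log K\leq CK^{-s/40}\log K$. The proposition follows by duality.
\end{proof}

\subsection{The entropy count}

Let $\Rc_r$ be the set of endpoints $\psi(t_1)$ of solutions with $t_1\leq T$, $\|u\|_{L^2}\leq r$ and $\sup_t\|\psi(t)\|_{H^s}\leq r$. Controls are extended by zero to $[0,T]$. Since $\Rc(\psi_0)=\bigcup_r\Rc_r$, it suffices to show that $\Rc_r$ is nowhere dense in $\Sc\cap H^s$. Below, $K$ is large and $c>0$ may decrease from line to line.

\emph{A weaker norm.} Put $M=K^{9/10}$ and
\[
\|f\|_K^2=\sum_k\min\{\jb k,M\}^{2s}|\hat f_k|^2.
\]
This norm is equivalent, uniformly in $K$, to $\inf\{\|f_1\|_{H^s}+M^s\|f_2\|:f=f_1+f_2\}$. Hence an operator bounded on both $L^2$ and $H^s$ is bounded for $\|\cdot\|_K$, uniformly in $K$. Moreover,
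\[
\|f\|_K\leq\|\Pj_{\leq K}f\|_{H^s}+K^{-s/10}\|f\|_{H^s}.
\]
Under \eqref{close}, Proposition~\ref{PROP:weak} therefore gives
\begin{equation}\label{weakK}
\|(U^u(t,t')-U^v(t,t'))f\|_K\leq CK^{-c}\|f\|_{H^s}.
\end{equation}

\emph{Upper bound.} Let $\psi^u(t_1),\psi^v(t_2)\in\Rc_r$, where $u,v$ satisfy \eqref{close} and $0\leq t_2-t_1\leq K^{-6}$. Put $D=\psi^u-\psi^v$. If $\kappa\neq0$, the difference of the nonlinear terms has the form $\alpha D+\beta\overline D$, with $\alpha,\beta$ bounded in the algebra $H^s\subset L^\infty$. In all cases, \eqref{mild} and \eqref{weakK} give
\[
\|D(t)\|_K\leq CK^{-c}+C\int_0^t\|D(t')\|_K\,dt',\qquad0\leq t\leq t_1.
\]
By Gr\"onwall's lemma, $\|D(t_1)\|_K\leq CK^{-c}$.

Next, the pair $(v\mathbf1_{[t_1,t_2]},0)$ satisfies \eqref{close}, because $\int_{t_1}^{t_2}|v|\leq rK^{-3}$. We also have $\|(e^{-i(t_2-t_1)A}-\mathrm{Id})f\|_K\leq CK^{-c}\|f\|_{H^s}$. Using \eqref{mild} and \eqref{weakK} on $[t_1,t_2]$, we get $\|\psi^v(t_2)-\psi^v(t_1)\|_K\leq CK^{-c}$. Altogether,
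\[
\|\psi^u(t_1)-\psi^v(t_2)\|_K\leq CK^{-c}.
\]

The primitives of the controls lie in a ball of $H^1((0,T);\R^p)$. By the theorem of Birman and Solomyak \cite{BS}, such a ball can be covered by $\exp(C/\eta)$ sets of diameter at most $\eta$ in the uniform norm. Also cut $[0,T]$ into $O(K^6)$ intervals of length at most $K^{-6}$. It follows that the closure of $\Rc_r$ in $H^s$ is covered by at most
\begin{equation}\label{upper}
\exp(CK^{5/2})
\end{equation}
sets of diameter at most $CK^{-c}$ for $\|\cdot\|_K$.

\emph{Lower bound.} Suppose that this closure contains all $\psi\in\Sc$ with $\|\psi-\psi_*\|_{H^s}<2\rho$, for some $\psi_*\in\Sc\cap H^s$ and $\rho>0$. Let $E_K$ be the span of the $e_k$ with $M/2\leq\jb k\leq M$. On $E_K$ the norms $\|\cdot\|_K$ and $\|\cdot\|_{H^s}$ coincide. Since $d\geq3$, its real dimension is at least $cM^3=cK^{27/10}$.

By a volume comparison, the ball of radius $\rho$ in $E_K$ contains at least $2^{\dim E_K}$ points $\zeta$ at mutual distance at least $\rho/2$. For these points $\|\zeta\|\leq CM^{-s}$, so
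\[
\frac{\psi_*+\zeta}{\|\psi_*+\zeta\|}=\psi_*+\zeta+o(1)\quad\text{in }H^s,
\]
uniformly in $\zeta$ as $K\to\infty$. For large $K$, these states belong to the closure of $\Rc_r$ and are at mutual distance at least $\rho/4$ for $\|\cdot\|_K$. Each set of the covering contains at most one of them. Since $\frac{27}{10}>\frac52$, this contradicts \eqref{upper}, and Theorem~\ref{THM:obstruction} is proved. \qed

\end{document}
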